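\documentclass[a4paper,10pt]{article}
\usepackage[margin=72pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\avg}{avg}

\title{Poissonian Level Spacings for an Explicit Schr\"odinger Operator on the Square}
\author{Claude}
\date{Autonomous unpublished manuscript}

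\begin{document}
\maketitle

\begin{abstract}
Consider the Dirichlet Schr\"odinger operator on $(0,\pi)^2$ with potential
$x^{-1}(\log(\pi/x))^A$, whose classical flow is integrable. We prove that its
eigenvalues converge locally to a Poisson process when $\log 2<A<1+\log 2$. In
particular their gap distribution exists and is exponential. This confirms the
prediction of Berry and Tabor for an individual operator on a bounded domain,
without averaging over a parameter or passing to a subsequence of energies. The
exponent $\log 2$ is sharp. The moments of the local counting function diverge,
and the proof rests instead on a counting argument for small Gaussian prime factors.
\end{abstract}

\section{Introduction}

Let $\lambda_1\le\lambda_2\le\dots$ be real numbers of density $d>0$, meaning that
$\#\{j:\lambda_j\le X\}\sim dX$. Their \emph{gap distribution} is
\[
 P(s):=\lim_{N\to\infty}\frac{\#\{j\le N: d(\lambda_{j+1}-\lambda_j)<s\}}{N},
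 \qquad s>0,
\]
provided the limit exists, and it is called \emph{Poissonian} when $P(s)=1-e^{-s}$.
In 1977 Berry and Tabor \cite{BT} conjectured that this is the law of the energy
levels of a quantum system with integrable classical flow, apart from exceptional
cases such as harmonic oscillators. A basic open problem is to prove this for a
single concrete system, see \cite[\S1.1]{KMW}. We do so for the operators
\[
 \mathcal H_A:=-\partial_x^2-\partial_y^2+V_A(x),\qquad
 V_A(x):=\frac{(\log(\pi/x))^A}{x},
\]
on the square $(0,\pi)^2$ with Dirichlet boundary conditions (that is, with form
domain $H_0^1$). Classically, this is a square billiard with one repelling wall.
The energies of the horizontal and the vertical motion are conserved separately,
so the flow is integrable. We list all eigenvalues with multiplicity. Their density
is $\pi/4$.

\begin{theorem}\label{thm:main}
If $\log 2<A<1+\log 2$, then the eigenvalues of $\mathcal H_A$ have Poissonian gap
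distribution. If $0<A\le\log 2$, then they do not.
\end{theorem}

For instance, the first assertion covers the potential $x^{-1}\log(\pi/x)$. We deduce
it from a result which describes the whole local picture. Say that $(\lambda_j)$ has
\emph{Poissonian local statistics} if, for $E$ chosen uniformly from $[0,X]$, the point
process $\sum_j\delta_{\lambda_j-E}$ converges in distribution to a Poisson process of
intensity $d$ as $X\to\infty$. Let $W\in C^2([1,\infty))$ be real valued and satisfy,
for all large $t$,
\begin{equation}\label{eq:W}
 tW'(t)\asymp(\log t)^A,\qquad t^2W''(t)\ll(\log t)^A.
\end{equation}

\begin{theorem}\label{thm:process}
Let $\log2<A<1+\log2$, let $W$ satisfy \eqref{eq:W}, and let $\mu_m=m^2+W(m)+o(1)$.
Then the numbers $\mu_m+n^2$, with $m,n\ge1$, have density $\pi/4$ and Poissonian local
statistics.
\end{theorem}

We check in the appendix that the spectrum of $\mathcal H_A$ has this form.

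Theorem \ref{thm:process} cannot be proved by the method of moments. Indeed, let $r(n)$
be the number of lattice points on the circle of radius $\sqrt n$. The points of this
circle with argument in $(0,\pi/4]$ give levels in an interval of length $O((\log n)^A)$.
Since $\sum_{n\le X}r(n)^j\asymp X(\log X)^{2^{j-1}-1}$, H\"older's inequality shows that
the $j$th moment of the number of levels in $[E,E+1]$ is
$\gg(\log X)^{2^{j-1}-1-(j-1)A}$. This is unbounded for large $j$, and already for $j=2$
when $A<1$.

\medskip
\textbf{Previous Work:} Most rigorous results on the Berry--Tabor conjecture concern the
pair correlation. Sarnak \cite{Sar} showed that it is Poissonian for almost all flat
two-tori. Explicit Diophantine examples were given by Eskin, Margulis and Mozes \cite{EMM}
for flat tori and rectangles, by Marklof \cite{Mar} for tori with flux, and by Kim, Marklof
and Welsh \cite{KMW} for three-dimensional boxes. Finitely many higher correlations are
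known for almost all tori of large dimension, by VanderKam \cite{Van}, and the triple
correlation is known on average over two-tori, by Aistleitner, Blomer and Radziwi\l\l\
\cite{ABR}. None of these results determines a gap distribution. Sinai \cite{Sin} and Major
\cite{Maj} obtained a full Poisson law in a model where the level curve of the Hamiltonian
is a sample path of a random process.

The square billiard itself is exceptional. Its levels are so degenerate that almost all
gaps vanish, see Connors and Keating \cite{CK}. If multiplicities are ignored, a Poisson law
follows from a conjecture of Hardy--Littlewood type \cite{FKR}. Our potential splits each
multiple level according to the angles of the lattice points on the corresponding circle.
K\'atai and K\"ornyei \cite{KK} and Erd\H os and Hall \cite{EH} proved that these angles
equidistribute on typical circles. Kurlberg and Lester \cite{KL}, whose work is closest to
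ours, proved that they have Poissonian gaps on a single typical circle. We use the
description of the angles as signed sums of angles of Gaussian primes which underlies those
papers.

The additional difficulty here is that about $(\log X)^{A-\log2}$ circles, with nearby values
of $n$, overlap at a given energy. One would like to know that they are independent, but the
joint distribution of the large prime factors of many nearby integers is out of reach. We show
that the small prime factors force a Poisson law, however the large ones behave. The upper
bound $A<1+\log 2$ is a limitation of this method, and we do not expect it to be necessary.
Our argument says nothing about a rectangle with Diophantine aspect ratio.

\subsection{Plan of Paper}

Section \ref{s:prelim} collects standard tools. The proof of Theorem \ref{thm:process}
then has three steps, which are combined in Section \ref{s:proof}.

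\begin{enumerate}[label={\tt [Step \arabic*]},leftmargin=*]
\item We write the generating functional of the spectrum as a product over circles, and
discard circles with an atypical factorization (Section \ref{s:circles}). If each circle could
be replaced by its angular average, a law of large numbers for $r(n)$ in very short intervals
would give the Poissonian value (Section \ref{s:main}).

\item We show that a circle samples a prescribed test function correctly, unless its small
prime factors lie in a set of weight $\exp(-c(\log\log X)^2)$. On the other hand, any circle is
described to high accuracy by $O((\log\log X)^2)$ bits. By the Chinese remainder theorem, a test
function built from $q$ circles is therefore sampled incorrectly by only $O(q+1)$ circles
(Section \ref{s:sampling}).

\item We apply this with a small random proportion $\rho$ of the circles. The expected sampling
error is a bounded holomorphic function of $\rho$, which allows us to pass from small $\rho$ to
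$\rho=1$ (Section \ref{s:error}).
\end{enumerate}

Weighing the length of a description against the independence of small primes is in the spirit
of Tao's entropy argument \cite{Tao}. Using a small subsample as the description recalls the
method of Kleitman and Winston \cite{KW}.

\medskip
\textbf{Notation:} The symbols $O$, $\ll$, $\asymp$ and $o$ have their usual meaning, and limits
are taken as $X\to\infty$. Implied constants may depend on $A$, $W$ and the test functions
$f,\chi$ below. They do not depend on the small parameters $\delta,\eta,\xi$ unless this is
indicated, whereas $o(\cdot)$ may depend on all of these. We put
\[
 \ell:=\log\log X,\qquad T:=(\log X)^A,\qquad \tau:=(\log X)^{-10},
\]
so that $2^\ell=(\log X)^{\log 2}$. We write $\T:=\R/2\pi\Z$, and $\meas$ for the Haar probability
measure on $\T$ and its powers. For $z\in\Z[i]\setminus\{0\}$, let $\Omega(z)$ be the number of
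Gaussian prime factors of $z$ with multiplicity. It depends only on $|z|^2$. A property holds for
\emph{almost all $z$} if it fails for $o(X)$ of the $z\in\Z[i]$ with $0<|z|^2\le3X$. The letter $k$
denotes an integer in $[X,2X]$, we write $\avg_k$ for the average over these integers, and
\emph{almost all $k$} means all but $o(X)$ of them.

\section{Preliminaries}\label{s:prelim}

We need the Tur\'an--Kubilius inequality in $\Z[i]$, in the following two cases. On average over
$0<|z|^2\le3X$ we have $(\Omega(z)-\ell)^2\ll\ell$. If $\cQ$ is a set of primes $p\equiv1\bmod4$
below $3X$ and $\mu=\sum_{p\in\cQ}2/p$, then the number of $p\in\cQ$ dividing $|z|^2$ differs from
$\mu$ by a quantity of mean square $O(\mu+1)$. We also need a sieve bound in narrow sectors.

\begin{lemma}\label{lem:sieve}
Let $R\ge2$, let $I\subset\T$ be an arc of length $|I|\ge R^{-1/2}$, and let $\mathcal S$ be the set
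of $z\in\Z[i]$ with $0<|z|\le R$ and $\arg z\in I$. Then $\mathcal S$ contains $O(|I|R^2/\log R)$
Gaussian primes, and
\[
 \sum_{z\in\mathcal S}2^{-\Omega(z)}\ll |I|R^2(\log R)^{-1/2}.
\]
\end{lemma}

\begin{proof}
An ideal $\mathfrak d$ contains $|I|R^2/(2N\mathfrak d)+O(R)$ elements of $\mathcal S$. Let $\cQ$ be any
set of prime ideals of norm at most $R^{1/100}$. Group them by the rational prime below them, and apply
the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} in dimension $2$ with level $R^{1/10}$. The
remainders total $O(R^{6/5})$. Hence the number of $z\in\mathcal S$ with no divisor in $\cQ$ is
\[
 \ll|I|R^2\prod_{\mathfrak p\in\cQ}(1-1/N\mathfrak p).
\]
Taking $\cQ$ as large as possible gives the first claim. For the second, put each prime ideal into $\cQ$
independently with probability $1/2$. Then $z$ survives with probability at least $2^{-\Omega(z)}$, and the
expected value of the product is $\prod(1-1/(2N\mathfrak p))\ll(\log R)^{-1/2}$.
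\end{proof}

Next we recall the Efron--Stein inequality \cite[Theorem 3.1]{BLM}. Let $\cR$ contain each element of a finite
set independently with probability $\rho$. Then any real function $Z(\cR)$ satisfies
\begin{equation}\label{eq:ES}
 \operatorname{Var}Z\le\rho\sum_i\mathbf E\big(Z(\cR\cup\{i\})-Z(\cR\setminus\{i\})\big)^2.
\end{equation}

\begin{lemma}\label{lem:montel}
Given $C,\delta>0$ and $0<\rho_0<1$, there is $\xi>0$ with the following property. Let $Q$ be holomorphic and
bounded by $C$ on the disc $|\rho-1|<1$. If $|Q|\le2\xi$ on a subset of $[\rho_0/2,\rho_0]$ of measure at least
$\rho_0/4$, then $|Q(1)|\le\delta$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\xi\to0$, and by Montel's theorem a subsequence converges locally
uniformly. The limit is non-zero at $1$ and vanishes on a subset of $[\rho_0/2,\rho_0]$ of positive measure,
which is impossible.
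\end{proof}

\section{Decomposition into Circles}\label{s:circles}

Until the last subsection of the paper, we fix $\vep>0$ with $\log2+\vep\le A\le1+\log2-\vep$.

\subsection{Smoothed Target}

For $z\in\Z[i]$ with $\re z,\im z\ge1$, put $\lambda(z):=|z|^2+W(\re z)$. Fix $f\in C_c^1(\R)$ and
$\chi\in C_c^1((0,\pi/2))$ with values in $[0,1]$. We extend $\chi$ by zero to $\T$, and set
$\Lambda:=\frac12\int\chi(\theta)\rd\theta\int f(u)\rd u$.

\begin{lemma}\label{lem:target}
We have
\[
 \lim_{X\to\infty}\frac1X\int_X^{2X}\prod_z\big(1-\chi(\arg z)f(\lambda(z)-E)\big)\rd E=e^{-\Lambda}.
\]
\end{lemma}

This lemma implies Theorem \ref{thm:process}. Indeed, $W(t)\ll(\log 2t)^{A+1}$, so the $\lambda(z)$ with $\arg z$
in an arc $I\subset(0,\pi/2)$ have density $|I|/2$. Hence we may let $\chi$ increase to the indicator function of
$(0,\pi/2)$. As $f$ is Lipschitz, we may also change the levels by $o(1)$. Summing over dyadic ranges gives
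\[
 \frac1X\int_0^X\prod_{m,n\ge1}\big(1-f(\mu_m+n^2-E)\big)\rd E\to\exp\Big(-\frac\pi4\int f\Big).
\]
By uniform approximation this holds for $f=1-e^{-h}$ with any $0\le h\in C_c(\R)$. Thus the Laplace functionals
converge to that of the Poisson process, which is equivalent to convergence in distribution
\cite[Theorem 4.11]{Kal}.

\subsection{Regular Circles}

For each prime $p\equiv1\bmod4$, fix a Gaussian prime of norm $p$ and call its argument $\theta_p$. Let
\[
 \cP:=\big\{p\equiv1\bmod4:\ (\log X)^{50}<p\le\exp((\log X)^{\vep/4})\big\},\qquad J:=\lfloor\vep\ell/10\rfloor,
\]
and let $\cA$ be the set of products of $J$ distinct primes from $\cP$. For $a\in\cA$, let $\nu_a$ be the law of
$\sum_{p\mid a}\pm\theta_p$ with independent fair signs. Its Fourier coefficients are
$\widehat\nu_a(m)=\prod_{p\mid a}\cos(m\theta_p)$. The next lemma lets us treat the $\theta_p$ as independent uniform
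variables when proving upper bounds.

\begin{lemma}\label{lem:transfer}
Let $U\subset\T^J$ be measurable and invariant under permutations of the coordinates. Let $\mathcal B\subset\cA$, and
suppose that for every $b\in\mathcal B$ the set $U$ contains all points within sup-distance $\tau$ of
$(\theta_p)_{p\mid b}$. Then $\sum_{b\in\mathcal B}1/b\le C_1^J\meas U$, where $C_1$ depends only on $\vep$.
\end{lemma}

\begin{proof}
Divide $\T$ into equal arcs $I$ of length between $\tau/2$ and $\tau$. Lemma \ref{lem:sieve}, applied on dyadic ranges,
gives $\sum_{p\in\cP,\,\theta_p\in I}1/p\le C\ell\meas I$. Each $b\in\mathcal B$ gives $J!$ ordered tuples of primes, and the
angles of each tuple lie in a product of arcs which is contained in $U$. So the sum is at most
$(C\ell)^J\meas(U)/J!$, and $J!\ge(J/e)^J$.
\end{proof}

Let $0<\gamma<1$ be a small constant, to be chosen in terms of $\vep$. Call $a\in\cA$ \emph{mixing} if
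$|\widehat\nu_a(m)|\le e^{-\gamma J}$ for $0<|m|\le T^2$. Call a positive integer $n=|z|^2\le3X$ \emph{regular} if
\begin{enumerate}[label=(\roman*)]
\item $\Omega(z)\le\ell+\ell^{2/3}$, and at least $\ell-\ell^{2/3}$ distinct primes $p\equiv1\bmod4$ divide $n$;
\item at most $\sqrt\ell$ primes $p\equiv 1\bmod 4$ with $p>X^{1/\ell^2}$ divide $n$;
\item $n=abn_0$ with $a,b,n_0$ pairwise coprime, $a,b\in\cA$, and $a$ mixing.
\end{enumerate}
For each regular $n$ we fix one pair $(a,b)$ as in (iii), and call it the \emph{seed} of $n$. By (i), regular integers satisfy
\begin{equation}\label{eq:rsize}
 2^{\ell-\ell^{2/3}}\le r(n)\le 2^{2+\ell+\ell^{2/3}}=o(T).
\end{equation}

\begin{lemma}\label{lem:regular}
If $\gamma$ is small enough, then $|z|^2$ is regular for almost all $z$.
\end{lemma}

\begin{proof}
Condition (i) follows from the Tur\'an--Kubilius inequality. The number of primes in (ii) has mean $O(\log\ell)$, so (ii)
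follows from Markov's inequality. Since $\sum_{p\in\cP}2/p\sim\vep\ell/4$, almost all $z$ have a norm divisible by at least $2J$
primes of $\cP$, and by the square of none.

It remains to discard those $z$ whose norm has a non-mixing divisor $a\in\cA$. For such $a$ there is $0<m\le T^2$ with
$|\cos m\theta_p|>e^{-2\gamma}$ for at least half of the $p\mid a$. If the angles are moved by at most $\tau$, this persists with
$e^{-3\gamma}$ in place of $e^{-2\gamma}$. The set where $|\cos m\theta|>e^{-3\gamma}$ has measure at most $C\sqrt\gamma$. Further, $a$ divides
$|z|^2$ for $O(2^JX/a)$ values of $z$. By Lemma \ref{lem:transfer}, we therefore discard
\[
 \ll X\,T^2\,(4C_1)^J(C\sqrt\gamma)^{J/2}
\]
values of $z$. As $\log T\ll J$, this is $o(X)$ for small $\gamma$.
\end{proof}

We fix such a $\gamma$. Given a constant $C\ge 1$, call $z$ \emph{crowded} if $|z|^2$ is regular and there is $z'\ne z$ with $|z'|=|z|$
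and $|\arg(z/z')|\le C/T$.

\begin{lemma}\label{lem:crowded}
For every fixed $C$, there are $o(X)$ crowded points.
\end{lemma}

\begin{proof}
Let $v=\gcd(z,z')$ and $z=vw$. Then $z'$ is a unit multiple of $v\overline w$, whence
\[
 0<\operatorname{dist}(\arg w,\tfrac\pi4\Z)\le C/T.
\]
There are $O(R^2/T)$ such $w$ with $|w|\le R$, because they lie on $O(R/T)$ horizontal, vertical or diagonal lattice lines. Thus the $w$
with $|w|\le T^2$ account for $O(X\log T/T)$ points $z$. For the others we use
$1\le2^{\ell+\ell^{2/3}}2^{-\Omega(v)}2^{-\Omega(w)}$, and apply Lemma \ref{lem:sieve} to both $v$ and $w$. Splitting into ranges $R/2<|w|\le R$, with
$R$ a power of two, bounds their contribution by a constant times
\[
 2^{\ell+\ell^{2/3}}\,\frac XT\sum_{T^2<R\le4\sqrt X}\big(\log R\cdot\log(8\sqrt X/R)\big)^{-1/2}\ll2^{\ell+\ell^{2/3}}\frac XT=o(X).\qedhere
\]
\end{proof}

\subsection{Energy Blocks}

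Fix a small $\eta>0$, and put $H:=\eta T$ and $B_k:=[k,k+H]$. Cut the integers of $[X,2X]$ into \emph{runs} of consecutive integers, each with between
$X^{1/3}$ and $2X^{1/3}$ elements. Fix a compact interval $\Theta\subset(0,\pi/2)$ containing $\supp\chi$. If the run containing $k$ starts at $t$, define
$g_k(\theta):=W(\sqrt t\cos\theta)$ for $\theta\in\Theta$. By \eqref{eq:W},
\begin{equation}\label{eq:g}
 g_k\ll(\log X)^{A+1},\qquad|g_k'|\asymp T,\qquad g_k''\ll T,
\end{equation}
and
\begin{equation}\label{eq:freeze}
 W(\sqrt x\cos\theta)=g_k(\theta)+O(X^{-1/2})\qquad\text{for }|x-k|\le(\log X)^3.
\end{equation}
Let $\cI_k$ be the set of regular $n$ for which $n+g_k(\Theta)$ meets $B_k+\supp f$. Its elements satisfy $|n-k|\le(\log X)^3$. By \eqref{eq:g} and
\eqref{eq:freeze}, a given $n$ lies in $\cI_k$ for $O(T)$ values of $k$. Hence
\begin{equation}\label{eq:N}
 N_k:=\sum_{n\in\cI_k}r(n)\qquad\text{satisfies}\qquad\avg_kN_k\ll T.
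\end{equation}
Suppressing the dependence on $k$, we attach to $n\in\cI_k$ the functions
\[
 S_n(E):=\sum_{|z|^2=n}\chi(\arg z)f(n+g_k(\arg z)-E),\qquad\psi_n:=\min(S_n,1),
\]
and the angular average
\[
 \overline S_n(E):=r(n)\,p_k(n-E),\qquad p_k(u):=\frac1{2\pi}\int\chi(\theta)f(u+g_k(\theta))\rd\theta.
\]
Taking $g_k(\theta)$ as the variable of integration and using \eqref{eq:g}, we find
\begin{equation}\label{eq:p}
 p_k\ll T^{-1},\qquad p_k'\ll T^{-2},\qquad\int p_k=\Lambda/\pi.
\end{equation}

If two terms of $S_n(E)$ are non-zero, then by \eqref{eq:g} both belong to crowded points, for a suitable $C$. Each crowded point contributes to
$O(H)$ of the blocks $B_k$. So Lemma \ref{lem:crowded} gives
\begin{equation}\label{eq:Spsi}
 \avg_k\frac1H\sum_{n\in\cI_k}\int_{B_k}(S_n-\psi_n)\rd E=o(1).
\end{equation}
Moreover, consider the $E\in[X,2X+H]$ at bounded distance from some $\lambda(z)$, where $z$ is crowded or has irregular norm. These form a set of measure
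$o(X)$. For all other $E\in B_k$, the product in Lemma \ref{lem:target} equals $\prod_{n\in\cI_k}(1-\psi_n(E))+o(1)$. Here we used \eqref{eq:freeze}, and the
fact that only $X^{o(1)}$ points $z$ are involved. Consequently, the average in Lemma \ref{lem:target} is
\begin{equation}\label{eq:Pi}
 \avg_k\Pi(k)+o(1),\qquad\text{where}\qquad\Pi(k):=\frac1H\int_{B_k}\prod_{n\in\cI_k}(1-\psi_n(E))\rd E.
\end{equation}

\section{Extracting the Main Term}\label{s:main}

Let $r^*(n):=r(n)$ for regular $n$ and $r^*(n):=0$ otherwise, and put $\mathcal M(x):=H^{-1}\sum_{x<n\le x+H}r^*(n)$. Restricting to typical integers is what allows
intervals shorter than $\log X$ in the next lemma; compare \cite{Sun} for divisor functions.

\begin{lemma}\label{lem:LLN}
We have $\int_0^{3X}|\mathcal M(x)-\pi|\rd x=o(X)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:regular} we have $\int_0^{3X}\mathcal M=(3\pi+o(1))X$. Hence it suffices to bound
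\[
 \int_\R\mathcal M^2=\frac1H\sum_{n,n'}r^*(n)r^*(n')\Big(1-\frac{|n-n'|}H\Big)_+
\]
from above by $(3\pi^2+o(1))X$. The terms $n=n'$ contribute $o(X)$, by \eqref{eq:rsize}. In the other terms we drop regularity and write $n=|z+u|^2$, $n'=|z|^2$.
They contribute at most $H^{-1}\sum_u\Sigma_u$, where $u\in\Z^2$, $0<|u|\le\sqrt{12X}$, and
\[
 \Sigma_u:=\sum_{\substack{|z|^2\le3X\\ 2\langle u,z\rangle+|u|^2\ne0}}\Big(1-\frac{\big|2\langle u,z\rangle+|u|^2\big|}{H}\Big)_+ .
\]
Let $g$ be the greatest common divisor of the coordinates of $u$. Then $2\langle u,z\rangle+|u|^2$ is a non-zero multiple of $g$. So $z$ lies on one of at most $2H/g$ lines, each
carrying $O(g\sqrt X/|u|)$ admissible points. Thus $\Sigma_u\ll H\sqrt X/|u|$. In particular, for fixed $\delta>0$, the $u$ with $|u|<\delta\sqrt X$ contribute $O(\delta HX)$ to $\sum_u\Sigma_u$.

For $|u|\ge\delta\sqrt X$, use the coordinates
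\[
 x=\frac{2\langle u,z\rangle+|u|^2}{H},\qquad y=\frac{\langle u^\perp,z\rangle}{|u|\sqrt X}.
\]
They turn $\Z^2$ into a translate of a lattice $L_u$ of covolume $2|u|/(H\sqrt X)$. The summand becomes $(1-|x|)_+$, and it is restricted to $y^2\le3-|u|^2/(4X)+o(1)$. Suppose the dual of $L_u$
has no non-zero vector of length at most $1/\delta$. Then $L_u$ has a fundamental cell of diameter $O(\delta)$, and comparison with an integral gives
\begin{equation}\label{eq:Sigmau}
 \Sigma_u\le\frac{H\sqrt X}{|u|}\Big(\sqrt{3-\frac{|u|^2}{4X}}+O(\delta)+o(1)\Big).
\end{equation}
If instead $(\alpha,\beta)$ is such a dual vector, then $v=2\alpha u/H+\beta u^\perp/(|u|\sqrt X)$ is a non-zero integer vector with $|v|\ll_\delta\sqrt X/H$ and $\langle v,u^\perp\rangle\ll_\delta1$. We may replace
$v$ by a primitive vector. Each primitive $v$ allows $O_\delta(\sqrt X/|v|)$ values of $u$. So there are $O_\delta(X/H)$ exceptional $u$ in total, and they contribute $o(HX)$. Finally, summing \eqref{eq:Sigmau} over $u$
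gives at most
\[
 2\pi H\sqrt X\int_0^{\sqrt{12X}}\sqrt{3-\frac{t^2}{4X}}\rd t+(O(\delta)+o(1))HX=(3\pi^2+O(\delta)+o(1))HX.
\]
As $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:mean}
We have $\displaystyle\avg_k\Big|\sum_{n\in\cI_k}\overline S_n(k)-\Lambda\Big|\ll\eta+o(1)$.
\end{proposition}

\begin{proof}
The sum equals $\sum_nr^*(n)p_k(n-k)$. Replace $p_k(n-k)$ by the mean of $p_k(x-k)$ over $n-H\le x<n$. By \eqref{eq:p} this changes each term by $O(r(n)H/T^2)$, and each $n$ is affected for $O(T)$ values of $k$.
So, with an average error of $O(\eta)$, the sum becomes
\[
 \int\mathcal M(x)p_k(x-k)\rd x=\Lambda+\int_0^{3X}(\mathcal M(x)-\pi)p_k(x-k)\rd x.
\]
For each $x$ there are $O(T)$ values of $k$ with $p_k(x-k)\ne0$, so $\sum_kp_k(x-k)\ll1$. Now apply Lemma \ref{lem:LLN}.
\end{proof}

\section{Sampling with Small Primes}\label{s:sampling}

For $n\in\cI_k$ and a bounded measurable function $G$ on $B_k$, define the \emph{bias}
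\[
 \beta_n(G):=\frac1{r(n)}\int_{B_k}(S_n-\overline S_n)\,G\rd E.
\]
Note that $|\beta_n(G)|\le2\|f\|_1\|G\|_\infty$. Writing $h=n-k$, we have
\begin{equation}\label{eq:Phi}
 \beta_n(G)=\frac1{r(n)}\sum_{|z|^2=n}\Phi(\arg z)-\widehat\Phi(0),\qquad
 \Phi(\theta):=\chi(\theta)\int_0^Hf(h+g_k(\theta)-u)\,G(k+u)\rd u.
\end{equation}
If $0\le G\le1$, then $|\Phi|\le C_0$ and $\Phi$ has Lipschitz constant at most $C_0T$, where $C_0$ is independent of $k$, $h$ and $G$. We call a real function on $\T$ with these two properties \emph{admissible}.

Let $(a,b)$ be the seed of $n$. By unique factorization, the distribution of $\arg z$ on the circle $|z|^2=n$ is the convolution of $\nu_a*\nu_b$ with a probability measure. Therefore
\begin{equation}\label{eq:seedbias}
 |\beta_n(G)|\le\|\Phi*\nu_a*\nu_b-\widehat\Phi(0)\|_\infty.
\end{equation}
The right hand side does not involve the other prime factors of $n$. We say that $(a,b)\in\cA^2$ is \emph{$\xi$-biased for $\Phi$} if $a$ is mixing and the right hand side exceeds $\xi$.

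\subsection{A Large Deviation Bound}

It is essential below that the constant $c$ does not depend on $\xi$.

\begin{proposition}\label{prop:LD}
There is $c>0$, depending only on $\vep$, with the following property. For every $\xi>0$, all sufficiently large $X$ and every admissible $\Phi$,
\[
 \sum_{(a,b)\ \xi\text{-biased for }\Phi}\frac1{ab}\le e^{-c\ell^2}.
\]
\end{proposition}

\begin{proof}
Fix a mixing $a$, and let $\Psi:=\Phi*\nu_a-\widehat\Phi(0)$. Since $\sum m^2|\widehat\Phi(m)|^2\ll T^2$, Parseval's identity gives
\[
 \|\Psi\|_2^2\ll e^{-2\gamma J}+T^{-2}\ll e^{-2\gamma J}.
\]
So the set $\mathcal E:=\{|\Psi|>\xi/4\}$ has measure $O_\xi(e^{-2\gamma J})$. Put $\alpha:=\xi/(8C_0)$. For $\omega\in\T$, let $U_\omega$ be the set of $\boldsymbol\theta\in\T^J$ such that
$\omega+\boldsymbol\sigma\cdot\boldsymbol\theta\in\mathcal E$ for at least $\alpha2^J$ of the vectors $\boldsymbol\sigma\in\{\pm1\}^J$.

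To bound $\meas U_\omega$, let $D:=\lfloor J/2\rfloor$. A subspace of $\R^J$ of dimension at most $D$ contains at most $2^D\le\alpha2^{J-1}$ sign vectors. Hence for $\boldsymbol\theta\in U_\omega$ there are at least $(\alpha2^{J-1})^D$
linearly independent $D$-tuples $(\boldsymbol\sigma_i)$ with $\omega+\boldsymbol\sigma_i\cdot\boldsymbol\theta\in\mathcal E$ for every $i$. For a fixed independent tuple, the map $\boldsymbol\theta\mapsto(\boldsymbol\sigma_i\cdot\boldsymbol\theta)_{i\le D}$ is a surjective
homomorphism $\T^J\to\T^D$, so it preserves Haar measure. There are at most $2^{JD}$ tuples, and Markov's inequality yields
\[
 \meas U_\omega\le\Big(\frac{2\meas\mathcal E}{\alpha}\Big)^D\le e^{-\gamma JD}
\]
for large $X$.

Let $U$ be the union of the $U_\omega$ over a $\tau$-dense set of $O(1/\tau)$ values of $\omega$. Suppose $(a,b)$ is $\xi$-biased, and $\boldsymbol\theta$ is within $\tau$ of $(\theta_p)_{p\mid b}$. As $TJ\tau\to0$, for one of these $\omega$ the mean of
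$\Psi(\omega+\boldsymbol\sigma\cdot\boldsymbol\theta)$ over $\boldsymbol\sigma$ exceeds $\xi/2$ in modulus. Since $|\Psi|\le2C_0$, this forces $\boldsymbol\theta\in U_\omega$. Thus Lemma \ref{lem:transfer} bounds the sum over $b$ by $O(C_1^J\tau^{-1}e^{-\gamma JD})$. The
same lemma gives $\sum_{a\in\cA}1/a\le C_1^J$. The whole sum is therefore at most $\exp(-\gamma J^2/2+O(\ell))$, and we may take $c=\gamma\vep^2/300$.
\end{proof}

\subsection{Describing a Circle}

Write a regular $n$ as $2^{e_0}m^2\prod_{i\ge1}p_i^{e_i}$, where $p_1<p_2<\dots$ are primes $\equiv1\bmod4$ and $m$ is composed of primes $\equiv3\bmod4$. The points of norm $n$ have the arguments
\[
 \frac\pi2j_0+\frac\pi4e_0+\sum_{i\ge1}(2j_i-e_i)\theta_{p_i},\qquad0\le j_0<4,\quad0\le j_i\le e_i.
\]
The \emph{type} of $n$ consists of the parity of $e_0$, the exponents $e_i$ for $i\ge 1$, and the angles $\theta_{p_i}$ rounded to multiples of $\tau$. Since $\sum_{i\ge1}e_i\le2\ell$, the pair $(n-k,\text{type of }n)$ takes at most
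$e^{C_2\ell^2}$ values as $k$ and $n\in\cI_k$ vary, with $C_2$ absolute.

Now let $k,k'$ lie in the same run, so that $g_k=g_{k'}$. Suppose $n\in\cI_k$ and $n'\in\cI_{k'}$ have the same type and $n-k=n'-k'$. The points of the two circles can be matched so that their arguments differ by at most $2\ell\tau$. Hence,
uniformly in $u$,
\begin{equation}\label{eq:type}
 \psi_n(k+u)-\psi_{n'}(k'+u)\ll r(n)T\ell\tau\ll(\log X)^{-6}.
\end{equation}

\subsection{Counting Biased Circles}

We shall use the following observation twice. Two elements of $\cI_k$ differ by less than any prime in $\cP$. So if $(a,b)$ is the seed of $n\in\cI_k$, then $ab$ is coprime to every other element of $\cI_k$.

\begin{proposition}\label{prop:count}
There is an integer $K\ge1$, depending only on $\vep$, such that for every fixed $\xi>0$ almost all $k$ have the following property. Let $0\le q\le(\log X)^{1-\vep/2}$, let $m_1,\dots,m_q\in\cI_k$, and put
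$G_i:=\prod_{j\le i}(1-\psi_{m_j})$. Then
\[
 \#\Big\{n\in\cI_k:\max_{0\le i\le q}|\beta_n(G_i)|>\xi\Big\}\le K(q+1).
\]
\end{proposition}

\begin{proof}
Fix a run and a value of $q$, and put $t:=K(q+1)$. If $k$ in this run violates the claim, then there are $m_1,\dots,m_q$, distinct $n_j=k+h_j\in\cI_k$, and indices $i_j\le q$, such that $|\beta_{n_j}(G_{i_j})|>\xi$ for $1\le j\le t$. Record the offsets
$m_i-k$, the types of the $m_i$, and the pairs $(h_j,i_j)$. There are at most $\exp(C_2\ell^2q+O(\ell t))$ possible records.

Fix a record which occurs, and one $k$ producing it. Let $\Phi_1,\dots,\Phi_t$ be the functions \eqref{eq:Phi} attached to its $t$ biases. For any other $k$ in the run with the same record, the corresponding functions differ from these by
$O(q(\log X)^{-6})=o(1)$, by \eqref{eq:type}. So by \eqref{eq:seedbias}, the seed $(a_j,b_j)$ of $k+h_j$ is $\xi/2$-biased for the fixed function $\Phi_j$.

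The numbers $a_jb_j$ are pairwise coprime, and $k\equiv-h_j\bmod a_jb_j$. Moreover
\begin{equation}\label{eq:modulus}
 \prod_{j\le t}a_jb_j\le\exp\big(2Jt(\log X)^{\vep/4}\big)=X^{o(1)}.
\end{equation}
Thus a given choice of seeds occurs for a proportion at most $2\prod_j(a_jb_j)^{-1}$ of the run. By Proposition \ref{prop:LD}, the record occurs for a proportion at most $2e^{-c\ell^2t}$. Choose $K\ge(2C_2+2)/c$. For large $X$, the sum over all records is then at most
$2e^{-\ell^2(q+1)}$, and the sum of this over $q\ge0$ is $o(1)$.
\end{proof}

Proposition \ref{prop:count} still allows each circle to have a few partners with which it overlaps heavily. We exclude this by describing the partner more economically.

\begin{lemma}\label{lem:pairs}
For almost all $k$, uniformly over distinct $n,m\in\cI_k$,
\[
 \frac1{r(n)}\int_{B_k}(S_n+\overline S_n)\,\psi_m\rd E=o(1).
\]
\end{lemma}

\begin{proof}
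By \eqref{eq:p} and \eqref{eq:rsize}, we have $\int\overline S_n\psi_m\ll r(n)r(m)/T=o(r(n))$. It therefore suffices to show, for each fixed $\xi>0$, that almost all $k$ satisfy $|\beta_n(\psi_m)|\le\xi$ for all distinct $n,m\in\cI_k$. One can then let $\xi$ tend to zero slowly.

Suppose this fails for $k,n,m$. Let $v$ be the largest divisor of $m$ composed of primes $p\equiv1\bmod4$ with $p\le X^{1/\ell^2}$. By (i) we have $v\le X^{2/\ell}$. By (ii), once $v$ is given, there are only $\exp(O(\ell^{3/2}))$ possibilities for the type of $m$ and the offsets $m-k$, $n-k$.
Fix these data and the run. As in the previous proof, the seed $(a,b)$ of $n$ is $\xi/2$-biased for a fixed admissible function. The conditions $v\mid m$ and $ab\mid n$ have coprime moduli with product $X^{o(1)}$, so they hold on a proportion at most $2/(vab)$ of the run. The exceptional
proportion is thus at most
\[
 \exp(O(\ell^{3/2}))\,e^{-c\ell^2}\sum_{v\le X}\frac1v=o(1).\qedhere
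\]
\end{proof}

\section{Bounding the Error Term}\label{s:error}

List $\cI_k$ as $n_1,\dots,n_M$, so that the weights $r_j:=r(n_j)$ are non-increasing. Define the polynomials
\[
 Q_j(\rho):=\beta_{n_j}\Big(\prod_{i<j}(1-\rho\,\psi_{n_i})\Big).
\]
If $0\le\psi\le1$ and $|\rho-1|\le1$, then $|1-\rho\psi|\le(1-\psi)+\psi|1-\rho|\le1$. Hence $|Q_j|\le2\|f\|_1$ on this disc.

\begin{proposition}\label{prop:error}
Fix $0<\delta<1$. For almost all $k$ we have $\sum_{j\le M}r_j|Q_j(1)|\ll\delta N_k+o(T)$.
\end{proposition}

\begin{proof}
Put $\rho_0:=\delta/K$, and take $\xi$ from Lemma \ref{lem:montel} with $C=2\|f\|_1$. By \eqref{eq:N}, almost all $k$ have $N_k\le\ell T$. For those $k$, \eqref{eq:rsize} gives
\begin{equation}\label{eq:M}
 M\le\ell\,T\,2^{-\ell+\ell^{2/3}}\le(\log X)^{1-\vep/2}.
\end{equation}
We also assume that $k$ satisfies the conclusions of Proposition \ref{prop:count} and Lemma \ref{lem:pairs}, and that $M\ge1$.

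Let $0<\rho<1$, and let $\cR$ contain each $i\le M$ independently with probability $\rho$. The random variable
\[
 Z_j:=\beta_{n_j}\Big(\prod_{i<j,\ i\in\cR}(1-\psi_{n_i})\Big)
\]
has mean $Q_j(\rho)$. We claim that it is concentrated. Let $\mu$ be the measure $r_j^{-1}(S_{n_j}+\overline S_{n_j})\rd E$ on $B_k$, whose mass is at most $2\|f\|_1$. Inserting $i<j$ into $\cR$ changes $Z_j$ by at most
\[
 \int\psi_{n_i}\prod_{l<j,\ l\in\cR\setminus\{i\}}(1-\psi_{n_l})\rd\mu\le\int\psi_{n_i}\rd\mu.
\]
We use each of these two bounds for one factor of the square in \eqref{eq:ES}, and obtain
\[
 \operatorname{Var}Z_j\le\Big(\max_{i<j}\int\psi_{n_i}\rd\mu\Big)\int\sum_{i<j}\rho\psi_{n_i}\prod_{l<j,\ l\ne i}(1-\rho\psi_{n_l})\rd\mu.
\]
The last integrand is at most $1$, since it is the probability that exactly one of a family of independent events occurs. So Lemma \ref{lem:pairs} gives $\operatorname{Var}Z_j=o(1)$, uniformly in $j$ and $\rho$. For large $X$, it follows that $|Q_j(\rho)|>2\xi$ implies $|Z_j|>\xi$ with
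probability at least $1/2$.

Let $m\le M$. For every outcome $\cR$, we may apply Proposition \ref{prop:count} to the list of those $n_i$ with $i\in\cR$ and $i\le m$. It shows that at most $K(\#(\cR\cap[1,m])+1)$ indices $j\le m$ have $|Z_j|>\xi$. Taking expectations,
\[
 \#\{j\le m:|Q_j(\rho)|>2\xi\}\le2K(\rho m+1).
\]
As the $r_j$ are non-increasing, partial summation turns this into
\begin{equation}\label{eq:weighted}
 \sum_{j:\,|Q_j(\rho)|>2\xi}r_j\le2K(\rho N_k+r_1).
\end{equation}

Call $j$ bad if $|Q_j|>2\xi$ on a subset of $[\rho_0/2,\rho_0]$ of measure greater than $\rho_0/4$. Integrating \eqref{eq:weighted} over this interval shows that the bad indices have total weight at most $4K(\rho_0N_k+r_1)=4\delta N_k+o(T)$. For them we use $|Q_j(1)|\le2\|f\|_1$. For all other $j$,
Lemma \ref{lem:montel} gives $|Q_j(1)|\le\delta$.
\end{proof}

\begin{remark}
The full strength of the hypothesis $A<1+\log2$ is used only in \eqref{eq:M}. It keeps the number of overlapping circles below $\log X$, so that the modulus \eqref{eq:modulus} is smaller than the length of a run.
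\end{remark}

\section{Proof of Lemma \ref{lem:target} and Theorem \ref{thm:main}}\label{s:proof}

\subsection{The Poisson Limit}

We insert the circles one at a time. Let $F_j:=\prod_{i\le j}(1-\psi_{n_i})$ and $\Pi_j:=H^{-1}\int_{B_k}F_j$, so that $\Pi_0=1$ and $\Pi_M=\Pi(k)$. In the identity
\[
 \Pi_{j-1}-\Pi_j=\frac1H\int_{B_k}\psi_{n_j}F_{j-1}\rd E,
\]
we replace $\psi_{n_j}$ by $S_{n_j}$, then by $\overline S_{n_j}$, and finally by the constant $x_j:=\overline S_{n_j}(k)$. Using \eqref{eq:p} for the last replacement, we get
\[
 \big|\Pi_j-(1-x_j)\Pi_{j-1}\big|\le\frac1H\int_{B_k}(S_{n_j}-\psi_{n_j})\rd E+\frac{r_j}H|Q_j(1)|+O\Big(\frac{r_jH}{T^2}\Big).
\]
Since $0\le x_j\ll r_j/T=o(1)$, we have $\prod_j(1-x_j)=\exp(-\sum_jx_j)+o(1)$. Sum the errors over $j$ and apply Proposition \ref{prop:error} with $\delta=\eta^2$. For almost all $k$, this gives
\[
 |\Pi(k)-e^{-\Lambda}|\ll\Big|\sum_jx_j-\Lambda\Big|+\frac1H\sum_j\int_{B_k}(S_{n_j}-\psi_{n_j})\rd E+\frac{\eta N_k}T+o(1).
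\]
For the remaining $k$ the left hand side is at most $1$. By Proposition \ref{prop:mean}, \eqref{eq:Spsi} and \eqref{eq:N}, we conclude that $\avg_k|\Pi(k)-e^{-\Lambda}|\ll\eta+o(1)$. As $\eta$ is arbitrary, \eqref{eq:Pi} yields Lemma \ref{lem:target}, and with it Theorem \ref{thm:process}. \qed

\subsection{The Gap Distribution}

Let $(\lambda_j)$ be the spectrum of $\mathcal H_A$. By the appendix it consists of the numbers $\mu_m+n^2$, where $\mu_m=m^2+W(m)+o(1)$ and $W$ satisfies \eqref{eq:W}. Put $X:=\lambda_{N+1}\sim4N/\pi$.

Suppose first that $\log2<A<1+\log2$. Up to $O(1/X)$, the probability that $(E,E+s]$ contains no eigenvalue is
\[
 \frac1X\sum_{j\le N}(\lambda_{j+1}-\lambda_j-s)_+.
\]
By Theorem \ref{thm:process}, this tends to $e^{-\pi s/4}$ for every $s>0$. These functions of $s$ are convex and their limit is differentiable, so their one-sided derivatives converge too. Hence the proportion of $j\le N$ with $\lambda_{j+1}-\lambda_j\ge s$ tends to $e^{-\pi s/4}$, that is, $P(s)=1-e^{-s}$.

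Now let $0<A\le\log2$, and fix $\delta>0$. The points on one circle $|z|^2=n\le X$ with $\re z\ge\delta\sqrt X$ give eigenvalues in an interval of length $O_\delta(2^\ell)$. By the Erd\H os--Kac theorem in $\Z[i]$ (see \cite{Liu}), the number of distinct prime factors of a uniformly chosen $z$ with $|z|^2\le X$ is
asymptotically normal, with mean and variance $\ell$. It differs from the number of primes $p\equiv1\bmod4$ dividing $|z|^2$ by a quantity of bounded mean. So a proportion at least $1/2-o(1)$ of the points lie on circles with $r(n)\ge2^{\ell+\ell^{1/4}}$, and there are only $O(X2^{-\ell-\ell^{1/4}})$ such circles.

Therefore at least $(1/2-O(\delta)-o(1))N$ of the first $N$ eigenvalues lie in $o(N)$ intervals of total length $o(N)$. For any fixed $s>0$, all but $o(N)$ of these eigenvalues are followed by a gap smaller than $s$. Thus the proportion of gaps smaller than $s$ has lower limit at least $1/2$ for every $s>0$, which rules
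out the Poissonian law. \qed

\section*{Appendix: The One-Dimensional Eigenvalues}

Let $0<A<2$ and $V=V_A$. By separation of variables, the eigenvalues of $\mathcal H_A$ are $\mu_m+n^2$ with $m,n\ge1$, where $\mu_m$ is the $m$th Dirichlet eigenvalue of $-\partial_x^2+V$ on $(0,\pi)$. We show that $\mu_m=m^2+W(m)+o(1)$ with
\[
 W(t)=\frac{L^{A+1}}{\pi(A+1)}+c_1L^A+c_2L^{A-1},\qquad L:=\log(\pi t),
\]
for certain constants $c_1,c_2$. This function satisfies \eqref{eq:W}.

Write $\mu_m=t^2$, so that $t\ge m$, and let $\phi\in H_0^1$ be a real eigenfunction. Then $\phi(x)\ll\sqrt x$, so $V\phi$ is integrable and $\phi\in C^1[0,\pi]$. Since $xV$ is integrable, Gronwall's inequality shows that $\phi'(0)\ne0$. Define a continuous Pr\"ufer angle by $\tan\vartheta=t\phi/\phi'$ and $\vartheta(0)=0$. Then
\[
 \vartheta'=t-t^{-1}V\sin^2\vartheta,\qquad0\le\vartheta(x)\le tx,\qquad\vartheta(\pi)=m\pi,
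\]
where the last equality is Sturm's oscillation theorem. We have $\int_0^\pi V(x)\min(1,tx)\rd x\ll L^{A+1}$. Hence $tx-\vartheta(x)\ll L^{A+1}/t$. In particular $t-m\ll L^{A+1}/t$, and
\[
 \sin^2\vartheta(x)-\sin^2tx\ll\min(1,tx)\,L^{A+1}/t.
\]
Integrating the equation for $\vartheta$ now gives
\[
 t^2-m^2=\frac{t+m}{\pi t}\int_0^\pi V\sin^2\vartheta\rd x=\frac1\pi\int_0^{\pi t}(L-\log u)^A\,\frac{1-\cos2u}u\rd u+o(1).
\]
On $[1,\pi t]$, the term without the cosine contributes exactly $L^{A+1}/(\pi(A+1))$. By the second mean value theorem, the cosine term contributes $O(L^{A-3})$ on $[L^3,\pi t]$. For $0<u\le L^3$ and large $t$, we have
\[
 (L-\log u)^A=L^A-AL^{A-1}\log u+O(L^{A-2}\log^2u).
\]
Insert this into the integral over $(0,1]$ and into the cosine term on $[1,L^3]$. The error is $O(L^{A-2}(\log L)^3)=o(1)$. The integrals of $u^{-1}\cos2u$ and $u^{-1}\log u\cos2u$ over $[1,L^3]$ differ from their limits by $O(L^{-3}\log L)$. Thus $t^2-m^2=W(t)+o(1)=W(m)+o(1)$, as claimed.

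\end{document}
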